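# Compactness of energy minimizing maps of higher and fractional order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that weak limits of minimizing biharmonic maps into an arbitrary closed manifold are minimizing, both in the interior and up to a flat Dirichlet boundary. The interior statement extends to Sobolev energies of every order $s>0$ and every exponent $1<p<\infty$. The main step is a substitute for Luckhaus' lemma in $W^{s,p}$. Beyond first order, retracting a map onto the skeleton of a fine grid costs too much energy, even if the map is smooth. We therefore retract the difference of the two maps that are to be glued, and we retract the maps themselves only where their oscillation is large. No monotonicity formula and no topological condition on the target are needed.

**Keywords:** biharmonic map · polyharmonic map · fractional harmonic map · Luckhaus lemma · compactness · tangent map.

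**MSC-2020:** 58E20 (primary) · 49J45 · 46E35 · 35J35.

## 1 Introduction

Blow-up arguments for maps into manifolds raise the question whether a limit of minimizers is again a minimizer. For harmonic maps, Schoen and Uhlenbeck [SU82] proved strong convergence of bounded sequences of minimizers, up to a subsequence. Minimality of the limit was obtained by Hardt and Lin [HL87] for sufficiently connected targets and by Luckhaus [Luc88] for all compact targets. Luckhaus' proof rests on a lemma that joins two nearby maps across a thin shell at a small cost in energy.

For biharmonic maps, whose regularity theory starts with [CWY99], the question has remained open. Hong and Wang [HW05, Lem. 3.3] answered it for spheres of dimension at least four. For general targets, Scheven [Sch08, Thm. 1.5] proved strong convergence by an analysis of defect measures. His comparison argument gives minimality only for homogeneous limits whose singular set is a linear subspace, see [Sch08, Lem. 4.2] and [BL15, Sect. 4.1]. Mazowiecka [Maz18, Introduction] leaves the same point open at the boundary and notes that no analogue of Luckhaus' lemma is known in this setting.

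For polyharmonic and $W^{s,p}$-harmonic maps, regularity of minimizers has been studied under topological restrictions on the target [Gas16, Vin25]. Compactness of minimizing fractional harmonic maps is known for spheres [MPS21] and, for general targets, on the line with $s<1/2$ [MSY18]. The case $s=1/2$, $p=2$ is related to a first-order free boundary problem, see the references in [MPS21]. The intrinsic fractional energies treated in [Rob18, WXZ25] reduce to weighted first-order problems.

Here we answer the question for all closed targets and all orders of differentiability.

Let $\Omega\subset\mathbb R^m$ be open and let $N\subset\mathbb R^L$ be a smooth compact submanifold without boundary. For $k\in\mathbb N$ and $1<p<\infty$ we consider functionals
$$
\mathcal F(u,A):=\int_A F(x,u,Du,\dots,D^ku)\,dx .
$$
The principal example is the bi-energy $\mathcal E(u,A):=\int_A|\Delta u|^2\,dx$, for which $k=p=2$.

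**Definition 1.1 (Minimizers).** A map $u\in W^{k,p}_{\rm loc}(\Omega,N)$ is a *minimizer* of $\mathcal F$ if $\mathcal F(u,A)\le\mathcal F(v,A)$ for every open $A\Subset\Omega$ and every $v\in W^{k,p}_{\rm loc}(\Omega,N)$ with $v=u$ a.e. in $\Omega\setminus A$. Minimizers of $\mathcal E$ are called *minimizing biharmonic maps*.

**Theorem 1.2.** *Let $u_n:\Omega\to N$ be minimizing biharmonic maps with $u_n\rightharpoonup u$ in $W^{2,2}_{\rm loc}(\Omega)$. Then $u$ is a minimizing biharmonic map and $u_n\to u$ in $W^{2,2}_{\rm loc}(\Omega)$. (Proved in Section 4.3.)*

The new assertion is the minimality of $u$. The version with Dirichlet data is Theorem 5.2. Since we do not use the Euler–Lagrange equation, the argument applies to a large class of energies. This includes the nonlocal energies $\mathcal G$ of non-integer order $s$ defined in (2.2).

**Theorem 1.3.** *Let $1<p<\infty$.*

*(a) (Local energies). Let $F$ satisfy Assumption 2.1, and let $u_n$ be minimizers of $\mathcal F$ with $u_n\rightharpoonup u$ in $W^{k,p}_{\rm loc}(\Omega)$. Then $u$ is a minimizer and $\mathcal F(u_n,A)\to\mathcal F(u,A)$ for every open $A\Subset\Omega$. If $F=|D^ku|^p$, then $u_n\to u$ in $W^{k,p}_{\rm loc}(\Omega)$. (Proved in Section 4.3.)*

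*(b) (Nonlocal energies). Let $s\in(0,\infty)\setminus\mathbb N$, and let $u_n$ be minimizers of $\mathcal G$ that converge to $u$ as in Assumption 2.3. Then $u$ is a minimizer of $\mathcal G$ and $u_n\to u$ in $W^{s,p}_{\rm loc}(\Omega)$. (Proved in Section 4.4.)*

To prove these results we have to turn a competitor for $u$ into competitors for the maps $u_n$. Without the constraint, a cut-off function would do this. The next theorem shows that the constraint can be restored by an arbitrarily small correction. We write
$$
e(f):=\sum_{j=1}^k|D^jf|^{kp/j},\qquad k:=\lceil s\rceil .
$$

**Theorem 1.4.** *Let $s>0$, $1<p<\infty$, and let $A\Subset B\Subset\Omega$ be non-empty open sets. Let $(u_n)$ and $(v_n)$ be bounded in $W^{s,p}_{\rm loc}(\Omega,N)$, with $u_n-v_n\to0$ in measure on $B\setminus\overline A$. For every $\varepsilon>0$ there are*

- *a subsequence (not relabeled) and a compact set $S\subset B\setminus\overline A$,*
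- *a function $\chi\in C_c^\infty(B,[0,1])$ with $\chi=1$ on $A$ and $\chi\in\{0,1\}$ outside $S$,*
- *maps $r_n\in W^{s,p}(\mathbb R^m,\mathbb R^L)$ that vanish outside $S$,*

*such that $w_n:=\chi v_n+(1-\chi)u_n+r_n$ has the following properties.*

*(a) (Constraint). $w_n\in N$ a.e. in $\Omega$.*

*(b) (Small corrector). $\|r_n\|_{W^{s,p}(\mathbb R^m)}\le\varepsilon$.*

*(c) (Small shell energy). If $s\in\mathbb N$, then $\int_S(1+e(w_n))\,dx\le\varepsilon$.*

*(Proved in Section 4.2.)*

We describe the construction. In first order, one composes two maps $u$ and $v$ with a retraction $\Phi$ onto a low-dimensional skeleton of a grid of size $\lambda$. On this skeleton the maps are uniformly close and can be interpolated. In second order, $D^2(u\circ\Phi)$ contains a term of size $\lambda^{-1}|Du|$. On a shell of width $\lambda$ it produces an energy of order $\lambda^{-1}$, even if $u$ is smooth. We use instead the ansatz
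$$
w=\Pi\big(u+\eta\,(v-u)\circ\Phi+\kappa(u\circ\Phi-u)\big).\tag{1.1}
$$
Here $\Pi$ is the projection onto $N$ and $\eta$ is a cut-off function. The map $\kappa$ vanishes near $0$ and is uniformly close to the identity.

Where $u$ oscillates little, the last term in (1.1) vanishes. The harmful terms then contain only lower derivatives of $v-u$, which converge strongly to zero. Where $u$ oscillates strongly, the last term keeps the argument of $\Pi$ close to $N$. The measure of this second region is bounded by $\lambda^{kp}\int|Du|^{kp}$, and this pays for the derivatives of $\Phi$.

Several ingredients are known. Interpolation on a skeleton is due to [Luc88], and averaging over translations of a grid goes back to [FF60]. Our grid maps combine the opening technique of [BL01] with the thickening technique of [BPV15]. The latter paper also controls lower-order terms on cubes of large oscillation by the Gagliardo–Nirenberg inequality. Fractional versions of these tools appear in [BM15, Det23]. Building competitors from the deviation between two maps is a device used for mutual recovery sequences, see [MS13] and, for rotation fields, [NR24, Sect. 4.3].

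**Structure of the paper.** Section 2 contains the assumptions and the facts on Sobolev spaces that we need. The corrector is defined in Section 3. In Section 4 we estimate it and deduce Theorems 1.2–1.4. Section 5 treats tangent maps and Dirichlet data for the bi-energy. A slicing lemma is proved in the appendix.

### 1.1 Notation

**Exponents.** Given $s>0$ and $1<p<\infty$, we set
$$
k:=\lceil s\rceil,\qquad q:=kp,\qquad \ell:=\lfloor sp\rfloor,\qquad \nu:=\min\{\ell,m\}-1 .
$$
Thus $k-1<s$ and $\nu<sp<\ell+1$. If $s\notin\mathbb N$, we also set $\sigma:=s-k+1\in(0,1)$.

**Norms.** We write $\|\cdot\|_p$ for the norm of $L^p(\mathbb R^m)$. For $s\in\mathbb N$ we set $[f]:=\|D^kf\|_p$. Otherwise $[f]:=\|\Gamma f\|_{L^p(\mathbb R^m\times\mathbb R^m)}$, where
$$
\Gamma f(x,y):=\frac{D^{k-1}f(x)-D^{k-1}f(y)}{|x-y|^{\sigma+m/p}} .
$$
We equip $W^{s,p}(\mathbb R^m)$ with the norm $(\|f\|_p^p+[f]^p)^{1/p}$.

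**Conventions.** We set $Y:=[0,1)^m$. "Periodic" means $\mathbb Z^m$-periodic. Sobolev maps are identified with Borel representatives. Unless stated otherwise, constants $C$ depend only on $m,s,p,N$ and on an $L^\infty$ bound for the maps involved.

## 2 Variational setting

**Target.** Fix $\delta>0$ and $\Pi\in C_c^\infty(\mathbb R^L,\mathbb R^L)$ such that $\Pi$ is the nearest point projection onto $N$ on $\{\operatorname{dist}(\cdot,N)\le2\delta\}$. Fix also $\kappa\in C^\infty(\mathbb R^L,\mathbb R^L)$ with
$$
\kappa(y)=0\ \text{ for }|y|\le\delta/2,\qquad|\kappa(y)-y|\le\delta\ \text{ for all }y.\tag{2.1}
$$

**Local energies.**

**Assumption 2.1.** The integrand $F(x,y,\xi_1,\dots,\xi_k)$ is measurable in $x$, continuous in the other variables and convex in $\xi_k$. For some constant $C_F$ it satisfies
$$
0\le F(x,y,\xi_1,\dots,\xi_k)\le C_F\Big(1+\sum_{j=1}^k|\xi_j|^{q/j}\Big).
$$

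**Remark 2.2.** The assumption covers $|\Delta u|^p$, $|D^ku|^p$ and the polyharmonic energies. No coercivity is required. It therefore also covers the intrinsic densities $|(\Delta u)^\top|^2$ and $|(D^2u)^\top|^2$ on $W^{2,2}_{\rm loc}(\Omega,N)$, where $\top$ denotes the projection onto $T_uN$.

**Nonlocal energies.** Let $s\notin\mathbb N$ and let $\hat\Omega\supset\Omega$ be open. The usual choices are $\hat\Omega=\Omega$ and $\hat\Omega=\mathbb R^m$. For $u\in W^{k-1,p}_{\rm loc}(\hat\Omega,\mathbb R^L)$ we set
$$
\mathcal G(u):=\iint_{\mathcal D}|\Gamma u|^p\,dx\,dy,\qquad\mathcal D:=\hat\Omega^2\setminus(\hat\Omega\setminus\Omega)^2.\tag{2.2}
$$
An $N$-valued map $u$ is a *minimizer* of $\mathcal G$ if $\mathcal G(u)<\infty$ and $\mathcal G(u)\le\mathcal G(v)$ for all $v\in W^{k-1,p}_{\rm loc}(\hat\Omega,N)$ that agree with $u$ outside a compact subset of $\Omega$.

**Assumption 2.3.** We have $\sup_n\mathcal G(u_n)<\infty$ and $u_n\to u$ in $W^{k-1,p}_{\rm loc}(\hat\Omega)$.

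Inside $\Omega$, the convergence follows from the energy bound after passing to a subsequence. It is thus a condition on the exterior data.

**Energy densities.** We need a density for $[f]^p$ that can be localized to a shell. Fix $\varphi\in C_c^\infty(B_1)$ with integral $1$ and vanishing moments of orders $1,\dots,k-1$. Write $f_\tau:=f*\tau^{-m}\varphi(\cdot/\tau)$. We set $e_s(f):=e(f)$ if $s\in\mathbb N$, and otherwise
$$
e_s(f):=\int_0^\infty\Big(\tau^{-sp}|f-f_\tau|^p+\tau^{(k-s)p}e(f_\tau)\Big)\frac{d\tau}\tau .
$$
In both cases,
$$
e_s\big(f(\lambda\,\cdot)\big)=\lambda^{sp}\,e_s(f)(\lambda\,\cdot).\tag{2.3}
$$

**Lemma 2.4.** *(a) For $f\in W^{s,p}(\mathbb R^m)\cap L^\infty$ and $h\in\mathbb R^m$,*
$$
\int_{\mathbb R^m}e_s(f)\,dx\le C[f]^p,\qquad\|f(\cdot+h)-f\|_q^q\le C|h|^{sp}[f]^p.
$$

*(b) Let $s\notin\mathbb N$, $f\in L^p(\mathbb R^m)$, and let $(f^t)_{0<t<t_0}$ be a measurable family in $W^{k,p}(\mathbb R^m)$. Then*
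$$
[f]^p\le Ct_0^{-sp}\|f\|_p^p+C\int_0^{t_0}\Big(t^{-sp}\|f-f^t\|_p^p+t^{(k-s)p}\|D^kf^t\|_p^p\Big)\frac{dt}t,
$$
*and $f\in W^{s,p}(\mathbb R^m)$ if the right-hand side is finite.*

*Proof.* We use two classical facts. The first is the Gagliardo–Nirenberg inequality [Nir59],
$$
\|D^jf\|_{q/j}\le C\|f\|_\infty^{1-j/k}\|D^kf\|_p^{j/k},\qquad1\le j\le k.
$$
It gives $\int e(f)\le C\|D^kf\|_p^p$, and hence (a) for $s\in\mathbb N$.

For the second, let $s\notin\mathbb N$, and let $\omega_k(f,t)$ be the supremum of the $L^p$ norms of the $k$-th differences of $f$ with step $|h|\le t$. Then $f\in L^p$ belongs to $W^{s,p}$ if and only if $\int_0^\infty t^{-sp}\omega_k(f,t)^p\,\frac{dt}t$ is finite, and this integral is comparable to $[f]^p$. See [Tri83, Sects. 2.5.7, 2.5.12]; the statement for seminorms follows from the one for norms by scaling.

Now (b) follows from the bounds $\omega_k(f,t)\le C\|f\|_p$ and $\omega_k(f,t)\le C\|f-f^t\|_p+Ct^k\|D^kf^t\|_p$.

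For (a) with $s\notin\mathbb N$, Taylor's formula and the moment conditions give
$$
\|f-f_\tau\|_p+\tau^k\|D^kf_\tau\|_p\le C\tau^{k-1}\omega_1(D^{k-1}f,\tau).
$$
The first estimate follows by applying the first fact to $f_\tau$ and the second, with order $\sigma$, to $D^{k-1}f$. Since $f$ is bounded and $q\ge p$, we also have
$$
\|f(\cdot+h)-f\|_q^q\le C\|f-f_\tau\|_p^p+C|h|^q\|Df_\tau\|_q^q .
$$
Averaging over $\tau\in(|h|,2|h|)$ bounds the right-hand side by $C|h|^{sp}\int e_s(f)$. ∎

## 3 Construction of the corrector

In this section and in Section 4.1 the grid has unit size. For $\ell\ge1$, let $X$ be the set of points with at least $m-\nu$ coordinates in $\frac12\mathbb Z$. It is a union of $\nu$-dimensional planes. For $\ell=0$ we set $X:=\emptyset$.

**Lemma 3.1 (Grid maps).** *There are a closed periodic null set $T$ and smooth maps $\rho:\mathbb R^m\setminus T\to(0,\frac14]$ and $P,\tilde P:\mathbb R^m\setminus T\to\mathbb R^m$ with the following properties.*

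*(a) The function $\rho$ is periodic, tends to $0$ at $T$, and satisfies $|D^j\rho|\le C_j\rho^{1-j}$ and $|Y\cap\{\rho\le t\}|\le Ct^{\ell+1}$.*

*(b) The maps $P-\mathrm{id}$ and $\tilde P-\mathrm{id}$ are periodic and bounded by $\sqrt m$. Moreover, $|D^jP|+|D^j\tilde P|\le C_j\rho^{-j}$ for $j\ge1$.*

*(c) For every $x\notin T$ we have $\tilde P(x)\in\mathbb Z^m$ or $P(x)\in X$.*

*Proof.* **Step 1 – The function $\rho$:** If $\ell\ge m$, take $T:=\emptyset$ and $\rho:=\frac14$. Otherwise let $T$ be the set of points with at least $\ell+1$ coordinates in $\frac12+\mathbb Z$. For $I\subset\{1,\dots,m\}$ with $|I|=\ell+1$ set
$$
g_I(x):=\Big(\sum_{i\in I}\cos^2\pi x_i\Big)^{-1},\qquad\rho:=\frac1{4\sqrt m}\Big(\sum_Ig_I\Big)^{-1/2}.
$$
Since $g_I\ge1/m$, we have $\rho\le\frac14$. The derivative bounds follow from $|D^jg_I|\le C_jg_I^{1+j/2}\le C_j\rho^{-2-j}$. If $\rho(x)\le t$, then $|\cos\pi x_i|\le Ct$ for all $i$ in some $I$. This gives the measure bound.

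Call an index $i$ *active* at $x$ if $\operatorname{dist}(x_i,\frac12+\mathbb Z)\le\rho(x)$. At most $\min\{\ell,m\}$ indices are active. Indeed, if $\ell<m$ and all $i\in I$ were active, then
$$
g_I^{-1}\le m\pi^2\rho^2<16m\rho^2\le g_I^{-1},
$$
which is impossible.

**Step 2 – The maps $P$ and $\tilde P$:** Choose $\beta,\tilde\beta\in C^\infty(\mathbb R,[0,1])$ with
$$
\beta=\begin{cases}0&\text{on }(-\infty,-1],\\ \frac12&\text{on }[-\frac12,\frac12],\\ 1&\text{on }[1,\infty),\end{cases}
\qquad
\tilde\beta=\begin{cases}0&\text{on }(-\infty,-\frac12],\\ 1&\text{on }[\frac12,\infty).\end{cases}
$$
Set $t_i(x):=(x_i-\lfloor x_i\rfloor-\frac12)/\rho(x)$ and
$$
P_i(x):=\lfloor x_i\rfloor+\beta(t_i(x)),\qquad\tilde P_i(x):=\lfloor x_i\rfloor+\tilde\beta(t_i(x)).
$$
If $i$ is not active, both values equal the integer nearest to $x_i$. In particular, the maps are smooth across $\{x_i\in\mathbb Z\}$. If $i$ is active, then $|t_i|\le1$ and $|D^jt_i|\le C_j\rho^{-j}$. This proves (b).

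Suppose $\tilde P_i(x)\notin\mathbb Z$. Then $|t_i(x)|<\frac12$, so $i$ is active and $P_i(x)\in\frac12+\mathbb Z$. In addition, there are at least $m-\min\{\ell,m\}$ inactive indices, and the corresponding coordinates of $P(x)$ are integers. Hence at least $m-\nu$ coordinates of $P(x)$ lie in $\frac12\mathbb Z$. This proves (c). ∎

We next localize these maps to a shell. Set $\Lambda:=4\sqrt m$, and let $d:\mathbb R^m\to\mathbb R$ be a $1$-Lipschitz function for which
$$
S:=\{|d|\le3\Lambda\},\qquad S':=\{|d|<4\Lambda\}
$$
are bounded. By mollifying functions of $d$ at unit scale, we obtain $\chi,\psi\in C^\infty(\mathbb R^m,[0,1])$ with
$$
\begin{gathered}
\chi=1\text{ on }\{d\le-1\},\qquad\chi=0\text{ on }\{d\ge1\},\\
\psi=1\text{ on }\{|d|\le\Lambda\},\qquad\operatorname{supp}\psi\subset S,\qquad|D\psi|\le1/\Lambda.
\end{gathered}
$$
All derivatives of $\chi$ and $\psi$ are bounded independently of $d$.

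Fix a non-negative $\theta\in C_c^\infty((-1,1)^m)$ with $\sum_{z\in\mathbb Z^m}\theta(\cdot-z)=1$, and let $Q:=P-\mathrm{id}$. For $a\in Y$ and $x\notin a+T$ define
$$
\rho_a(x):=\rho(x-a),\qquad\Phi_a(x):=x+\psi(x)Q(x-a),
$$
$$
\eta_a(x):=\sum_{z\in\mathbb Z^m,\ d(a+z)<0}\theta\big(\tilde P(x-a)-z\big).
$$
Then $0\le\eta_a\le1$ and
$$
|D^j\Phi_a|+|D^j\eta_a|\le C\rho_a^{-j},\qquad1\le j\le k.\tag{3.1}
$$

Only points $z$ with $|a+z-x|\le\Lambda/2$ contribute to $\eta_a(x)$. Hence $\eta_a=\chi\in\{0,1\}$ on $\{|d|\ge\Lambda\}$. Moreover, $\eta_a(x)\in\{0,1\}$ whenever $\tilde P(x-a)\in\mathbb Z^m$. Since $\Phi_a(x)=a+P(x-a)$ on $\{|d|\le\Lambda\}$, Lemma 3.1 (c) gives
$$
0<\eta_a(x)<1\quad\Longrightarrow\quad\Phi_a(x)\in a+X.\tag{3.2}
$$

**Definition 3.2.** For bounded Borel maps $f,g:\mathbb R^m\to\mathbb R^L$ and $a\in Y$ we set
$$
\begin{aligned}
h_a&:=\eta_a\,(g-f)\circ\Phi_a+\kappa(f\circ\Phi_a-f),\\
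R_a(f,g)&:=\Pi(f+h_a)-(1-\chi)\Pi(f)-\chi\,\Pi(g).
\end{aligned}
$$

Outside $S$ we have $\Phi_a=\mathrm{id}$ and $\eta_a=\chi\in\{0,1\}$, so $R_a(f,g)=0$ there. By (2.1),
$$
\big|f+h_a-\big(f\circ\Phi_a+\eta_a\,(g-f)\circ\Phi_a\big)\big|\le\delta.\tag{3.3}
$$

## 4 Proofs

We first show that, on average over $a$, the corrector $R_a$ is controlled by the energy in $S'$. Theorem 1.4 then follows by choosing a shell that carries little energy and a suitable translation. The compactness statements are obtained by comparison.

### 4.1 Estimates for the corrector

The maps $\Phi_a$ are degenerate, but on average they do not concentrate measure.

**Lemma 4.1 (Averaging).** *Let $W,G\ge0$ be Borel functions with $W$ periodic, and let $f\in C^1(\mathbb R^m,\mathbb R^L)$. Then*
$$
\int_Y\int_SW(x-a)\big(G+G\circ\Phi_a\big)\,dx\,da\le3\int_YW\int_{S'}G,\tag{4.1}
$$
$$
\int_Y\int_SW(x-a)\,|f\circ\Phi_a-f|^q\,dx\,da\le C\int_YW\int_{S'}|Df|^q.\tag{4.2}
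$$

*Proof.* For fixed $x$, substitute $y=x-a$. By periodicity, $y$ may again be taken in $Y$, and $\Phi_a(x)$ becomes $x+\psi(x)Q(y)$.

Now fix $y$ and $t\in[0,1]$. The map $x\mapsto x+t\psi(x)Q(y)$ differs from the identity by a map with Lipschitz constant at most $\frac14$. It is therefore injective. Its Jacobian is $1+tD\psi\cdot Q(y)\ge\frac34$, and it maps $S$ into $S'$. A change of variables gives (4.1). The same change of variables and the bound
$$
|f(x+\psi(x)Q(y))-f(x)|^q\le C\int_0^1|Df(x+t\psi(x)Q(y))|^q\,dt
$$
give (4.2). ∎

In particular, if $Z$ is a null set, then $S\cap\Phi_a^{-1}(Z)$ is a null set for a.e. $a$.

To deal with the singular set $a+T$, we decompose dyadically in $\rho_a$. Choose $\zeta\in C_c^\infty((\frac12,2))$ with $\sum_{i\in\mathbb Z}\zeta(2^it)=1$ for $t>0$. Set
$$
R_{a,i}(f,g):=\zeta(2^i\rho_a)\,R_a(f,g).
$$
Then $R_a=\sum_{i\ge1}R_{a,i}$ outside $a+T$. We shall apply Lemma 4.1 with $W_i:=\mathbf 1_{\{\rho\le2^{1-i}\}}$, for which $\int_YW_i\le C2^{-i(\ell+1)}$.

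**Lemma 4.2.** *(a) For bounded Borel maps $f,g,f',g'$,*
$$
\int_Y\|R_{a,i}(f,g)-R_{a,i}(f',g')\|_p^p\,da\le C2^{-i(\ell+1)}\int_{S'}\big(|f-f'|^p+|g-g'|^p\big).
$$

*(b) If $f,g$ are smooth and bounded, then $R_{a,i}=R_{a,i}(f,g)$ is smooth and*
$$
\int_Y\Big(\|R_{a,i}\|_p^p+2^{-ikp}\|D^kR_{a,i}\|_p^p\Big)da\le C2^{-i(\ell+1)}\int_{S'}\Big(e(f)+e(g)+\sum_{j=0}^{k-1}|D^j(g-f)|^p\Big).
$$

*Proof.* The value $R_a(f,g)(x)$ is a Lipschitz function of the values of $f$ and $g$ at $x$ and at $\Phi_a(x)$. Thus (a) follows from (4.1).

For (b), we drop the index $a$ and set
$$
b:=g-f,\qquad G:=\sum_{j=0}^{k-1}|D^jb|,\qquad M:=\big(e(f)+e(g)+e(f)\circ\Phi+e(g)\circ\Phi\big)^{1/q},
$$
$$
Z:=\{|f\circ\Phi-f|>\delta/2\}.
$$

**Step 1 – A rough bound:** Consider the following property of a function $H$:
$$
|D^jH|\le C\rho^{-j}(1+M)^j\qquad\text{for }0\le j\le k.\tag{4.3}
$$
It holds for $f,g,\chi$ and $\eta$. The derivative $D^j(f\circ\Phi)$ is a sum of terms
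$$
\big((D^lf)\circ\Phi\big)\big[D^{j_1}\Phi,\dots,D^{j_l}\Phi\big],\qquad j_1+\dots+j_l=j,
$$
and by (3.1) each is bounded by $CM^l\rho^{-j}$. Hence (4.3) holds for $f\circ\Phi$, and likewise for $g\circ\Phi$.

The property is preserved by sums, by products and by composition from the left with a fixed smooth map. It therefore holds for $h$, for $R$, and for the matrix fields
$$
H_1:=\int_0^1D\Pi(f+th)\,dt,\qquad H_2:=\chi\int_0^1D\Pi(f+tb)\,dt.
$$

**Step 2 – Improved bound:** We claim that
$$
\sum_{j=0}^k\rho^j|D^jR|\le C\big(M^k+\mathbf 1_Z+G+G\circ\Phi\big).\tag{4.4}
$$
At points where $M\ge1$, and at points of $Z$, this follows from Step 1.

Consider a point outside $Z$ with $M<1$. All derivatives of $\kappa$ vanish on the closed ball of radius $\delta/2$. So at this point $h$ and its derivatives agree with those of $\eta\,(b\circ\Phi)$. By (3.1) and the chain rule,
$$
\rho^j\big(|D^jh|+|D^jb|\big)\le C\big(G+G\circ\Phi+M^k\big),\qquad0\le j\le k.
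$$
The term $M^k$ accounts for $D^kb$ and $(D^kb)\circ\Phi$. Now write
$$
R=\big(\Pi(f+h)-\Pi(f)\big)-\chi\big(\Pi(f+b)-\Pi(f)\big)=H_1h-H_2b.
$$
Since $M<1$, Step 1 gives $\rho^j(|D^jH_1|+|D^jH_2|)\le C$. The product rule yields (4.4).

**Step 3 – Averaging:** The function $\zeta(2^i\rho)$ vanishes near the singular set. Its $j$-th derivatives are bounded by $C2^{ij}$, and $\rho$ is comparable to $2^{-i}$ on its support. Moreover, $\mathbf 1_Z\le(2/\delta)^q|f\circ\Phi-f|^q$. Restoring the index $a$, we obtain from (4.4) that
$$
|R_{a,i}|^p+2^{-ikp}|D^kR_{a,i}|^p\le C\,\mathbf 1_S\,W_i(\cdot-a)\Big(M^q+|f\circ\Phi_a-f|^q+G^p+G^p\circ\Phi_a\Big).
$$
Lemma 4.1 now gives (b). ∎

**Proposition 4.3.** *Let $f,g\in W^{s,p}(\mathbb R^m,\mathbb R^L)\cap L^\infty$. Then $R_a(f,g)\in W^{s,p}(\mathbb R^m)$ for a.e. $a\in Y$, and*
$$
\int_Y\|R_a(f,g)\|_{W^{s,p}}^p\,da\le C\,\mathcal I,\qquad
\mathcal I:=\int_{S'}\big(e_s(f)+e_s(g)\big)+\|g-f\|^p_{W^{k-1,p}(\mathbb R^m)}.
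$$
*The constant does not depend on $d$.*

*Proof.* Write $R_{a,i}:=R_{a,i}(f,g)$ and $R^\tau_{a,i}:=R_{a,i}(f_\tau,g_\tau)$. It suffices to prove
$$
\int_Y\|R_{a,i}\|^p_{W^{s,p}}\,da\le C2^{i(sp-\ell-1)}\,\mathcal I.\tag{4.5}
$$
Indeed, $sp<\ell+1$, so the series $\sum_iR_{a,i}$ then converges absolutely in $L^p(Y,W^{s,p})$.

**Step 1 – Integer order:** By Lemma 4.2 (a), $R^\tau_{a,i}\to R_{a,i}$ in $L^p(Y\times\mathbb R^m)$ as $\tau\to0$. Since $D^jf,D^jg\in L^{q/j}$, the right-hand side in Lemma 4.2 (b) for $(f_\tau,g_\tau)$ converges to the one for $(f,g)$. Weak compactness in $L^p$ gives (4.5).

**Step 2 – Non-integer order:** Apply Lemma 2.4 (b) to $R_{a,i}$, with $t_0=2^{-i}$ and with the family $R_{a,i}^\tau$, where $\tau=2^it$. Use also
$$
\|R_{a,i}\|_p^p\le C\int_{1/2}^1\big(\|R_{a,i}-R^\tau_{a,i}\|_p^p+\|R^\tau_{a,i}\|_p^p\big)\,d\tau.
$$
We find that $\|R_{a,i}\|^p_{W^{s,p}}$ is at most
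$$
C2^{isp}\int_0^1\Big(\tau^{-sp}\|R_{a,i}-R^\tau_{a,i}\|_p^p+\tau^{(k-s)p}\big(\|R^\tau_{a,i}\|_p^p+2^{-ikp}\|D^kR^\tau_{a,i}\|_p^p\big)\Big)\frac{d\tau}\tau.
$$
We integrate over $a$ and apply both parts of Lemma 4.2. The terms containing $f-f_\tau$, $g-g_\tau$, $e(f_\tau)$ and $e(g_\tau)$ are bounded by $\int_{S'}(e_s(f)+e_s(g))$. For the remaining terms we use $\|D^j(g-f)_\tau\|_p\le C\|D^j(g-f)\|_p$ and $\int_0^1\tau^{(k-s)p}\frac{d\tau}\tau<\infty$. This proves (4.5). ∎

### 4.2 Gluing; Proof of Theorem 1.4

**Step 1 – Choice of the shell:** Let $4d_0:=\operatorname{dist}(A,\mathbb R^m\setminus B)$ and $O:=\{d_0<\operatorname{dist}(\cdot,A)<3d_0\}$. Choose $\xi\in C_c^\infty(B\setminus\overline A,[0,1])$ with $\xi=1$ on $O$, and set
$$
f_n:=\xi u_n,\qquad g_n:=\xi v_n,\qquad b_n:=g_n-f_n.
$$
These maps are bounded in $W^{s,p}(\mathbb R^m)\cap L^\infty$ and have a common compact support. Since $k-1<s$, compact embedding gives $b_n\to0$ in $W^{k-1,p}$. By Lemma 2.4 (a),
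$$
K:=\sup_n\int_O\big(1+e_s(f_n)+e_s(g_n)\big)<\infty.
$$

Let $J$ be an integer so large that $\lambda:=d_0/(4\Lambda J)\le1$. The set $O$ contains $J$ disjoint shells of the form
$$
S'=\{|\operatorname{dist}(\cdot,A)-t|<4\Lambda\lambda\}.
$$
For each $n$, one of them satisfies
$$
\int_{S'}\big(1+e_s(f_n)+e_s(g_n)\big)\le K/J.\tag{4.6}
$$
After passing to a subsequence, this is the same shell for all $n$.

We apply Section 3 with $d(x):=(\operatorname{dist}(\lambda x,A)-t)/\lambda$ to the maps $f_n(\lambda\,\cdot)$ and $g_n(\lambda\,\cdot)$, and then scale back. We keep the symbols $S,S',\chi,\eta_a,\Phi_a$ for the objects in the original variables. The resulting perturbation and corrector are denoted by $h_{n,a}$ and $r_{n,a}$. Then $S$ and $\chi$ have the properties stated in the theorem, and $r_{n,a}=0$ outside $S$.

By Proposition 4.3, (2.3) and (4.6), and since $\lambda\le1$,
$$
\limsup_{n\to\infty}\int_Y\|r_{n,a}\|^p_{W^{s,p}}\,da\le CK/J,\tag{4.7}
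$$
with $C$ independent of $J$. The term containing $b_n$ carries negative powers of $\lambda$. It disappears in the limit because $\lambda$ is fixed.

**Step 2 – Choice of the translation:** Let $Y_n$ be the set of $a\in Y$ for which
$$
|b_n\circ\Phi_a|\le\delta\qquad\text{a.e. on }\{0<\eta_a<1\}.\tag{4.8}
$$
If $\ell=0$, the set in (4.8) is empty by (3.2), so $Y_n=Y$. If $\ell\ge1$, we apply Lemma A.1 to $b_n(\lambda\,\cdot)$. Together with (3.2) and the observation on null sets after Lemma 4.1, it gives $|Y\setminus Y_n|\to0$.

The same observation shows that, for a.e. $a$, the maps $f_n\circ\Phi_a$ and $g_n\circ\Phi_a$ take values in $N$ a.e. on $S$. By (4.7) and Chebyshev's inequality, for large $n$ we can choose $a_n\in Y_n$ with this property such that $r_n:=r_{n,a_n}$ satisfies
$$
\|r_n\|_{W^{s,p}}^p\le CK/J.\tag{4.9}
$$
For large $J$ this is (b).

**Step 3 – The constraint:** Outside $S$, the map $w_n$ equals $u_n$ or $v_n$. On $S$ we have $f_n=u_n\in N$ and $g_n=v_n\in N$ a.e. Definition 3.2 therefore gives $w_n=\Pi(f_n+h_{n,a_n})$ there.

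Consider the map
$$
f_n\circ\Phi_{a_n}+\eta_{a_n}\,b_n\circ\Phi_{a_n}
$$
on $S$. It lies in $N$ where $\eta_{a_n}\in\{0,1\}$. By (4.8), it lies within distance $\delta$ of $N$ elsewhere. By (3.3), $f_n+h_{n,a_n}$ lies within distance $2\delta$ of $N$. This proves (a).

**Step 4 – The shell energy:** Let $s=k$. On $S$, the product rule gives
$$
e(w_n)\le C\big(e(f_n)+e(g_n)+e(r_n)\big)+C_\lambda\sum_{0\le l<j\le k}|D^lb_n|^{q/j}.
$$
For $l<k$, the sequence $D^lb_n$ tends to zero in $L^p$ and is bounded in $L^{q/l}$, where $q/0:=\infty$. Since $p\le q/j<q/l$, the last sum tends to zero in $L^1$.

The maps $r_n$ are bounded in $L^\infty$ independently of $n$ and $J$. Hence Lemma 2.4 (a) and (4.9) give $\int e(r_n)\le CK/J$. Together with (4.6), we obtain
$$
\limsup_{n\to\infty}\int_S(1+e(w_n))\le CK/J.
$$
Taking $J$ large and discarding finitely many $n$ proves (c). ∎

**Remark 4.4 (Locality).** We may take $J$ so large that $\sqrt m\,\lambda<\varepsilon$. Then $\Phi_a$ moves points by less than $\varepsilon$. Let $V$ be an open set whose $\varepsilon$-neighborhood lies in $\Omega$. Suppose that on this neighborhood $u_n=v_n$, and that $|u_n(x)-u_n(y)|\le\delta/2$ there whenever $|x-y|<\varepsilon$. Then $h_{n,a}=0$ on $V\cap S$ by (2.1), and therefore $r_n=0$ on $V$.

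### 4.3 Local energies; Proof of Theorems 1.2 and 1.3 (a)

We use the following form of Ioffe's theorem [Iof77]. The integral of a non-negative Carathéodory integrand that is convex in its last argument is lower semicontinuous, provided the last argument converges weakly in $L^1$ and the others converge strongly in $L^1$. With Rellich's theorem this gives
$$
\mathcal F(u,U)\le\liminf_{n\to\infty}\mathcal F(u_n,U)\qquad\text{for every measurable }U\Subset\Omega.\tag{4.10}
$$
These energies are finite by Assumption 2.1 and Lemma 2.4 (a). Moreover, $u\in N$ a.e.

Let $A$ and $v$ be as in Definition 1.1. Pass to a subsequence along which $\mathcal F(u_n,A)$ tends to its upper limit. Choose $B$ with $A\Subset B\Subset\Omega$ and apply Theorem 1.4 with $v_n:=v$. Set $U:=\{\chi=1\}\cup S$. Then $A\subset U\Subset B$, and
$$
w_n=v\ \text{ on }U\setminus S,\qquad w_n=u_n\ \text{ outside }U.
$$
Minimality of $u_n$ and Theorem 1.4 (c) give
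$$
\mathcal F(u_n,U)\le\mathcal F(w_n,U)\le\mathcal F(v,A)+\mathcal F(u,U\setminus A)+C_F\varepsilon.
$$
We apply (4.10) on $U\setminus A$ and on $A$. Since $\varepsilon$ is arbitrary, it follows that
$$
\mathcal F(u,A)\le\liminf_{n\to\infty}\mathcal F(u_n,A)\le\limsup_{n\to\infty}\mathcal F(u_n,A)\le\mathcal F(v,A).\tag{4.11}
$$
Thus $u$ is a minimizer, and the choice $v=u$ gives convergence of the energies.

If $F=|D^ku|^p$, strong convergence follows from the uniform convexity of $L^p$. For the bi-energy we obtain in the same way $\Delta u_n\to\Delta u$ in $L^2_{\rm loc}$. The interior $W^{2,2}$ estimate for the Laplacian then completes the proof of Theorem 1.2. ∎

### 4.4 Nonlocal energies; Proof of Theorem 1.3 (b)

By Fatou's lemma, $\mathcal G(u)<\infty$. Let $v$ be $N$-valued with $\mathcal G(v)<\infty$ and $v=u$ outside an open set $A\Subset\Omega$. Set $b_n:=u_n-u$. The sequence $\Gamma b_n$ is bounded in $L^p(\mathcal D)$. Pass to a subsequence along which $\iint_{A\times A}|\Gamma b_n|^p$ tends to its upper limit and $\Gamma b_n\to0$ a.e.

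Choose $B$ with $A\Subset B\Subset\Omega$, and apply Theorem 1.4 with $v_n:=v$ and $\varepsilon\le1$. Extend $w_n$ by $u_n$ to $\hat\Omega$. Since $(1-\chi)(u-v)=0$, we have
$$
w_n=v+(1-\chi)b_n+r_n.
$$

**Step 1 – The cut-off function:** Let $\chi_*(x,y):=\min\{\chi(x),\chi(y)\}$. We claim that
$$
\Gamma(\chi b_n)-\chi_*\Gamma b_n\to0\qquad\text{in }L^p(\mathcal D).\tag{4.12}
$$
Write $\beta_n:=D^{k-1}b_n$. The difference $D^{k-1}(\chi b_n)-\chi\beta_n$ vanishes if $k=1$. Otherwise it is supported in $B$ and contains only derivatives of $b_n$ of order at most $k-2$. It therefore tends to zero in $W^{1,p}(\mathbb R^m)$, and hence in $W^{\sigma,p}(\mathbb R^m)$.

Distinguishing which of $\chi(x)$ and $\chi(y)$ is smaller, we also find
$$
\begin{aligned}
&\big|\chi(x)\beta_n(x)-\chi(y)\beta_n(y)-\chi_*(x,y)\big(\beta_n(x)-\beta_n(y)\big)\big|\\
&\qquad\le|\chi(x)-\chi(y)|\big(\mathbf 1_B(x)|\beta_n(x)|+\mathbf 1_B(y)|\beta_n(y)|\big).
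\end{aligned}
$$
The integral $\int|\chi(x)-\chi(y)|^p|x-y|^{-m-\sigma p}\,dy$ is bounded uniformly in $x$, and $\beta_n\to0$ in $L^p(B)$. This proves (4.12).

**Step 2 – Comparison:** The Brezis–Lieb lemma [BL83] states that $\|H+H_n\|^p=\|H\|^p+\|H_n\|^p+o(1)$ in $L^p$, if $(H_n)$ is bounded in $L^p$ and tends to zero a.e. With (4.12), it gives
$$
\begin{aligned}
\mathcal G(u_n)&=\mathcal G(u)+\iint_{\mathcal D}|\Gamma b_n|^p+o(1),\\
\mathcal G(w_n-r_n)&=\mathcal G(v)+\iint_{\mathcal D}(1-\chi_*)^p|\Gamma b_n|^p+o(1).
\end{aligned}
$$
The upper limit of the second expression is bounded independently of $\varepsilon$. Minimality and Theorem 1.4 (b) thus give
$$
\mathcal G(u_n)\le\mathcal G(w_n)\le\mathcal G(w_n-r_n)+C\varepsilon
$$
for large $n$, with $C$ depending on the energy bounds but not on $\varepsilon$. Since $0\le\chi_*\le1$ and $\chi_*=1$ on $A\times A$, we conclude that
$$
\mathcal G(u)+\limsup_{n\to\infty}\iint_{A\times A}|\Gamma b_n|^p\le\mathcal G(v).
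$$
Hence $u$ is a minimizer. The choice $v=u$ gives strong convergence. ∎

## 5 Discussion of the biharmonic case

**Tangent maps.** Let $u$ be a minimizing biharmonic map in dimension $m\ge5$. Its rescalings $u(x_0+t\,\cdot)$ are bounded in $W^{2,2}_{\rm loc}(\mathbb R^m)$ as $t\to0$, see [Sch08, Lem. A.2]. Their weak limits are the tangent maps of $u$ at $x_0$. Rescaling preserves minimality, so Theorem 1.2 applies on every ball. No information on the singular set of the limit is needed.

**Corollary 5.1.** *Every tangent map of a minimizing biharmonic map into a closed manifold is a minimizing biharmonic map on $\mathbb R^m$.*

**Dirichlet data.** We finally treat a flat boundary, as in [Maz18]. For $\gamma\in W^{2,2}(B_1,N)\cap C(\overline{B_1})$ set
$$
\mathcal A(\gamma):=\{w\in W^{2,2}(B_1,N):w=\gamma\text{ a.e. on }B_1\cap\{x_m<0\}\}.
$$
This prescribes $w$ and $Dw$ on the flat boundary of the upper half ball. We call $u\in\mathcal A(\gamma)$ *minimizing in* $\mathcal A(\gamma)$ if $\mathcal E(u,B_1)\le\mathcal E(w,B_1)$ for all $w\in\mathcal A(\gamma)$ that agree with $u$ outside a compact subset of $B_1$. These variations may reach the flat boundary.

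**Theorem 5.2.** *Let $\gamma_n\to\gamma$ in $W^{2,2}(B_1,N)\cap C(\overline{B_1})$. Let $u_n$ be minimizing in $\mathcal A(\gamma_n)$, and let $u_n\rightharpoonup u$ in $W^{2,2}(B_1)$. Then $u$ is minimizing in $\mathcal A(\gamma)$ and $u_n\to u$ in $W^{2,2}_{\rm loc}(B_1)$.*

*Proof.* Clearly $u\in\mathcal A(\gamma)$. Let $v\in\mathcal A(\gamma)$ agree with $u$ outside $B_t$, and fix $t<t_1<t_2<t_3<1$. As in Section 4.3, it suffices to show
$$
\limsup_{n\to\infty}\mathcal E(u_n,B_t)\le\mathcal E(v,B_t).\tag{5.1}
$$
We may assume that the upper limit is a limit.

**Step 1 – Moving away from the boundary:** Choose $\xi\in C_c^\infty(B_1,[0,1])$ with $\xi=1$ on $B_{t_3}$. For small $\tau\in(0,t_1-t)$, the map
$$
\Psi(x):=(x_1,\dots,x_{m-1},x_m-\tau\xi(x))
$$
is a diffeomorphism of $B_1$. Set
$$
\tilde u_n:=\Pi(u_n\circ\Psi+\gamma_n-\gamma_n\circ\Psi),\qquad\tilde v_n:=\Pi(v\circ\Psi+\gamma_n-\gamma\circ\Psi).
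$$
As $n\to\infty$, both $\gamma_n-\gamma_n\circ\Psi$ and $\gamma_n-\gamma\circ\Psi$ converge to $\gamma-\gamma\circ\Psi$ in $W^{2,2}\cap L^\infty$. This limit tends to zero in the same space as $\tau\to0$. For small $\tau$ and large $n$ we therefore have:

- $\tilde u_n$ and $\tilde v_n$ are $N$-valued and bounded in $W^{2,2}(B_1)$;
- $\tilde u_n=\tilde v_n=\gamma_n$ on $\{x_m<\tau\xi(x)\}$;
- $\tilde u_n=u_n$ outside $\operatorname{supp}\xi$;
- $\tilde u_n-\tilde v_n\to0$ in measure on $B_1\setminus B_{t_1}$.

We next compare energies. For $w$ and $c$ in bounded subsets of $W^{2,2}(B_1)\cap L^\infty$, the chain rule and the Gagliardo–Nirenberg inequality give
$$
\|\Pi(w+c)-\Pi(w)\|_{W^{2,2}}\le C\big(\|c\|_{W^{2,2}}+\|c\|_{L^\infty}\big).
$$
In addition, $\det D\Psi=1+O(\tau)$ and
$$
|\Delta(w\circ\Psi)-(\Delta w)\circ\Psi|\le C\tau\,(|Dw|+|D^2w|)\circ\Psi.
$$
Here the constants also depend on $\xi$ and on the bounds in $W^{2,2}$. Hence there is $\alpha(\tau)$, tending to zero as $\tau\to0$, such that for large $n$ and all measurable $U\subset B_1$,
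$$
|\mathcal E(\tilde u_n,U)-\mathcal E(u_n,\Psi(U))|+|\mathcal E(\tilde v_n,U)-\mathcal E(v,\Psi(U))|\le\alpha(\tau).\tag{5.2}
$$

**Step 2 – Comparison:** Apply Theorem 1.4 to $\tilde u_n$ and $\tilde v_n$, with $A=B_{t_1}$, $B=B_{t_2}$ and $\varepsilon<\min\{\tau,t_3-t_2\}$. The maps $\gamma_n$ are equicontinuous. So for small $\varepsilon$, Remark 4.4 applies with $V=B_{t_2}\cap\{x_m<0\}$. It follows that $w_n\in\mathcal A(\gamma_n)$. Moreover, $w_n=u_n$ outside $\operatorname{supp}\xi$.

With $U:=\{\chi=1\}\cup S$, minimality and Theorem 1.4 (c) give
$$
\mathcal E(u_n,B_1)\le\mathcal E(\tilde v_n,U)+C\varepsilon+\mathcal E(\tilde u_n,B_1\setminus U).
$$
By (5.2),
$$
\mathcal E(u_n,\Psi(U))\le\mathcal E(v,\Psi(U))+C\varepsilon+2\alpha(\tau).
$$
The set $\Psi(U)$ contains $B_t$, and $v=u$ on $\Psi(U)\setminus B_t$. Lower semicontinuity on the latter set yields
$$
\limsup_{n\to\infty}\mathcal E(u_n,B_t)\le\mathcal E(v,B_t)+C\varepsilon+2\alpha(\tau).
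$$
Letting $\varepsilon\to0$ and then $\tau\to0$ proves (5.1). ∎

## A Appendix

### A.1 Uniform convergence on generic planes

For $b\in L^p(\mathbb R^m)$ we set $b^*:=\sup_{l\ge0}|b_{2^{-l}}|$, with the mollification from Section 2. Then $|b|\le b^*$ a.e.

**Lemma A.1.** *Let $\ell\ge1$. Let $(b_n)$ be bounded in $W^{s,p}(\mathbb R^m)\cap L^\infty$, with $b_n\to0$ in $L^p$. Then*
$$
\lim_{n\to\infty}\int_Y\sup_{a+X}\,(b_n^*)^q\,da=0.
$$

*Proof.* Write $\|H\|_X:=(\int_Y\sup_{a+X}|H|^q\,da)^{1/q}$. Up to permutations of the coordinates, $X$ is a finite union of sets $\mathbb R^\nu\times(\frac12\mathbb Z)^{m-\nu}$. For smooth $H$, any $\nu$-plane $V$ and any $\tau>0$, the Sobolev embedding on cubes of side $\tau$ gives
$$
\sup_V|H|^q\le C\tau^{-\nu}\sum_{j=0}^\nu\tau^{jq}\int_V|D^jH|^q.
$$
Summing over the planes in $a+X$ and integrating over $a$, we obtain
$$
\|H\|_X\le C\tau^{-\nu/q}\sum_{j=0}^\nu\tau^j\|D^jH\|_q.\tag{A.1}
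$$

Let $b=b_n$. Applying (A.1) to $b_\tau$ gives $\|b_\tau\|_X\le C\tau^{-\nu/q}\|b\|_q$. The function $D^j(b_\tau-b_{\tau/2})$ is the convolution of $b$ with a kernel that has mean zero, support in $B_\tau$ and $L^1$ norm at most $C\tau^{-j}$. Hence (A.1) and Lemma 2.4 (a) give
$$
\|b_\tau-b_{\tau/2}\|_X\le C\tau^{-\nu/q}\sup_{|h|\le\tau}\|b(\cdot+h)-b\|_q\le C\tau^{(sp-\nu)/q}[b]^{p/q}.
$$

For every $l_0$ we have
$$
b^*\le\sum_{l\le l_0}|b_{2^{-l}}|+\sum_{l\ge l_0}|b_{2^{-l}}-b_{2^{-l-1}}|.
$$
Since $\nu<sp$, it follows that
$$
\|b_n^*\|_X\le C_{l_0}\|b_n\|_q+C2^{-l_0(sp-\nu)/q}[b_n]^{p/q}.
$$
The maps $b_n$ are uniformly bounded, so $\|b_n\|_q\to0$. We let first $n\to\infty$ and then $l_0\to\infty$. ∎
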